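# Lower bounds for skein modules, and a counterexample to the Gunningham–Safronov conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dimension of the Kauffman bracket skein module of a closed 3-manifold over $\mathbb Q(A)$ is at least the number of components of its $SU(2)$, or $SO(3)$, representation variety. In particular it is never zero, as conjectured by Detcherry, Kalfagianni and Sikora. The dimension is one only for $S^3$ and connected sums of copies of $S^1\times S^2$. We also disprove the conjecture that the dimension is computed by sheaf-theoretic $SL_2(\mathbb C)$ Floer homology.

## 1. Introduction

Manifolds are connected and oriented. Write $\mathcal S_{\mathbb Z}(M)$ for the Kauffman bracket skein module over $\mathbb Z[A^{\pm1}]$, and $\mathcal S(M)$ for its extension to $\mathbb F=\mathbb Q(A)$.

At $A=-1$ the skein module is the ring of $SL_2$-characters [Bu1, PS]. At other roots of unity it is tied to that ring by the Chebyshev–Frobenius homomorphism [BW, BL]. A central question is how much of this geometry survives for generic $A$.

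For closed $M$, the space $\mathcal S(M)$ is finite dimensional [GJS, BD, JR], and there is an explicit upper bound [Be]. Apart from computations for special families, the best lower bounds we know are due to Detcherry, Kalfagianni and Sikora [DKS]:

* $\mathcal S(M)\neq0$ if $M$ is a rational homology sphere.
* $\dim\mathcal S(M)$ is at least the number of $SL_2(\mathbb C)$-characters, provided the skein module is *tame*. Tameness fails whenever there are infinitely many characters, for instance if $b_1(M)>0$.

They conjectured that $\mathcal S(M)$ is never zero. We prove a bound with no hypothesis on $M$.

**Theorem A.** *For every closed 3-manifold $M$, and for both $G=SU(2)$ and $G=SO(3)$,*
$$\dim\mathcal S(M)\ \ge\ |\pi_0\operatorname{Hom}(\pi_1M,G)|.$$
*In particular, $\mathcal S(M)\ne0$ for every compact 3-manifold.*

The case with boundary follows from the closed case, since capping off with handlebodies induces a surjection of skein modules.

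**Theorem B.** *A closed 3-manifold has $\dim\mathcal S(M)=1$ if and only if it is $S^3$ or a connected sum of copies of $S^1\times S^2$.*

The conjectural exact formula ([GJS, §6.3], [GS, Conjecture D]) is
$$\dim\mathcal S(M)=\dim H^0(R(M),\phi).$$
Here $R(M)=\operatorname{Hom}(\pi_1M,SL_2(\mathbb C))$ and $\phi$ is its Donaldson–Thomas perverse sheaf. The right side is the rank of the Floer group $HP^0_\#(M)$ of [AM]. The formula has been verified for infinite families [DKS]. It is false in general.

**Theorem C.** *Let $Y$ be obtained by gluing two right-handed trefoil exteriors, matching the meridian of each with the Seifert fibre of the other. Then $\dim\mathcal S(Y)=19$, while $\dim H^0(R(Y),\phi)=18$.*

Following [GM], we use Witten–Reshetikhin–Turaev (WRT) invariants as linear functionals. The difficulty is to show that they do not vanish on links that stay fixed as the level $r$ grows. We split the functional into one piece for each component of the representation variety. Unitarity shows that each piece is nonzero on some link of length $o(r)$. A $q$-holonomic system of recurrences then transfers this to links of bounded length.

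Sections 2–5 prove Theorem A, and Section 6 proves Theorem B. Section 7 proves Theorem C and is independent of the others.

## 2. The unitary TQFT

Throughout, $C$ denotes a positive constant independent of $r$, which may change from line to line.

### Curves

Put $u(z)=z$ if $G=SU(2)$, and $u(z)=2-z^2$ if $G=SO(3)$. The function $u(-\operatorname{tr})$ on $SU(2)$ descends to $G$. It takes values in $[-2,2]$, and equals $-2$ only at the identity of $G$.

Characters determine $G$-representations up to conjugacy. By Noetherianity, the values of $u(-\operatorname{tr})$ on finitely many elements of $\pi_1M$ suffice. Choose a Heegaard splitting $M=H_1\cup_\Sigma H_2$ of genus $g\ge2$ in which these elements are represented by simple curves on $\Sigma$. For example, place them in the 1-skeleton of a triangulation.

Let $\mathfrak i_j$ be the kernel of the surjection $\mathcal S_{\mathbb Z}(\Sigma)\to\mathcal S_{\mathbb Z}(H_j)$. Attaching handles imposes only handle slide relations, so
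$$\mathcal S_{\mathbb Z}(M)=\mathcal S_{\mathbb Z}(\Sigma)/(\mathfrak i_1+\mathfrak i_2).\tag{1}$$

Write $H_1=F\times[0,1]$, where $F\subset\Sigma$ is a ribbon neighbourhood of a trivalent graph $\Gamma$. Let $\alpha_e$ be the meridians of its edges, and let $\beta_e$ be those of a trivalent spine of $H_2$.

The multicurves $\omega_c$ in $F$ are indexed by the finitely generated monoid of admissible colourings $c$ of $\Gamma$. Give $\omega_c$ weight $|c|=\sum c_e$. Then (see [FKL])
$$\omega_c\,\omega_{c'}=A^{n}\omega_{c+c'}+\text{multicurves of lower weight},\qquad n=n(c,c')\in\mathbb Z.\tag{2}$$
The indecomposable colourings give finitely many simple curves, which we call *generators*.

Let $\gamma_1,\dots,\gamma_m$ list the curves chosen first, the $\alpha_e$, the $\beta_e$, and the generators. Define
$$t(\rho)=\big(u(-\operatorname{tr}\rho(\gamma_i))\big)_i\in[-2,2]^m,\qquad Z_\Sigma=t\big(\operatorname{Hom}(\pi_1\Sigma,SU(2))\big).$$
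Let $Z\subset Z_\Sigma$ be the subset on which all $\alpha$- and $\beta$-coordinates equal $-2$.

Every $G$-representation of $\pi_1M$ lifts to $SU(2)$ over the free group $\pi_1H_2$. Hence $Z$ is homeomorphic to $\operatorname{Hom}(\pi_1M,G)/G$. Call its components $Z_1,\dots,Z_s$. We must prove $\dim\mathcal S(M)\ge s$.

### Standard facts

Let $r\to\infty$ through integers congruent to $1$ modulo $4$. Put $A_r=A_\infty e^{i\pi/2r}$, with $A_\infty=-1$ for $SU(2)$ and $A_\infty=i$ for $SO(3)$. This root of unity has order $4r$, respectively $2r$. Let $V$ be the corresponding TQFT space of $\Sigma$. We use the following facts from [BHMV].

**(T1)** $V$ is a Hilbert space on which $\mathcal S_{\mathbb Z}(\Sigma)$ acts, with $A=A_r$. Simple curves act by self-adjoint operators with spectrum in $\{2\cos(\pi n/r):0<n<r\}$. Put $\tau_i=u(\gamma_i)$. By the fusion rule, a fixed curve changes the eigenvalue of $\tau_i$ by at most $C/r$.

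**(T2)** The empty handlebodies give unit vectors $e_1,e_2$, with $\langle e_1,\mathfrak i_1V\rangle=0$ and $\mathfrak i_2e_2=0$. Up to a factor independent of $L$, the number $\langle e_1,Le_2\rangle$ is the WRT invariant of $(M,L)$.

**(T3)** For $|c|\le r/10$, the spin networks $\Gamma_c\subset H_1$ are nonzero orthogonal vectors, and
$$\alpha_e\Gamma_c=\pm2\cos\big(\pi(c_e+1)/r\big)\Gamma_c.$$
Each $\Gamma_c$ is $\omega_c$ plus terms of lower weight. For fixed $c'$ we have $\|\Gamma_{c+c'}\|\ge r^{-C}\|\Gamma_c\|$, because the ratio of squared norms is a product of boundedly many quantum integers and their inverses.

**(T4)** The $SU(2)$ theory is the tensor product of the $SO(3)$ theory with a theory in which simple curves act as involutions [BHMV, Theorem 1.5]. Thus $\gamma^2$ acts as $\gamma^2\otimes1$, and $e_2$ is a product vector.

Let $V_n$ be the span of the $\Gamma_c$ with $|c|\le n$, and put $Q=\sum_e(u(\alpha_e)+2)\ge0$. Then $Q$ preserves $V_n$, and
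$$Q\ge (n/r)^2/C\quad\text{on }V_n^\perp\qquad(n\le r/10).\tag{3}$$

To see this, use the standard joint eigenbasis of the $\alpha_e$. It is indexed by admissible colourings with vertex sums at most $2r-4$, with only even colours for $SO(3)$, and its joint eigenvalues are distinct. For $SU(2)$, (3) is immediate. For $SO(3)$, a basis vector violating (3) has every colour within $n/(10g)$ of $0$ or of $r-2$. The edges of the second kind form a mod 2 cycle. Replacing $c_e$ by $r-2-c_e$ on this cycle gives an admissible colouring of weight at most $n$ with the same eigenvalues. So the vector lies in $V_n$.

A *box* is a product $J=\prod J_i\subset[-2,2]^m$ of closed intervals, which may be points or empty.

**Lemma 1.** *Suppose that, along a sequence of levels, unit vectors $v_r$ satisfy $\|1_K(\tau_i)v_r\|\to0$ for every $i$ and every closed set $K$ disjoint from $J_i$. Then $J$ meets $Z_\Sigma$.*

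*Proof.* By (T4) we may work in the $SU(2)$ theory, keeping the same $u$. Consider the $C^*$-algebra of bounded sequences of operators modulo sequences tending to zero. The skein algebra maps to it with $A\mapsto-1$. The image is commutative and spanned by self-adjoint elements, so it generates an algebra $C(\Omega)$. By [Bu1, PS], each point of $\Omega$ gives a real $SL_2(\mathbb C)$-character of $\pi_1\Sigma$.

Every free homotopy class contains a knot in $\Sigma\times[0,1]$ with one maximum and one minimum. Its operator is $b^*a$, where $a$ and $b$ are given by trivial arcs and map $V$ to the space of $\Sigma$ with two points coloured $1$. The Hermitian form on that space is definite [BHMV, Theorem 4.11], and $a^*a=b^*b=-A_r^2-A_r^{-2}$. Hence the operator has norm at most $2$.

Our characters therefore take values in $[-2,2]$, so they are $SU(2)$-characters. A limit of the vector states of the $v_r$ is a probability measure on $\Omega$ supported where $t\in J$. ∎

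Fix three scales:
$$D=\lfloor r/\log r\rfloor,\qquad \ell=\lfloor r/(\log r)^3\rfloor,\qquad d=\lfloor(\log r)^{30}\rfloor.$$

**Lemma 2.** *For $z\in Z$, put $W=\prod_{i=1}^m\big(1-(\tau_i-z_i)^2/16\big)^d$ and $w=We_2$. Then for large $r$,*
$$\|w\|^2\ge d^{-C},\qquad\langle w,Qw\rangle\le Cd^{-1/3}\|w\|^2.$$

*Proof.* By (T4) we may again work in the $SU(2)$ theory. Let $x$ be $W^*W$ or $W^*QW$, regarded as a combination of words of length $O(d)$ in the $\gamma_i$. It has norm at most $C$ at *every* level.

Let $f(A)$ be the coefficient of the empty spin network in the image of $x$ in the skein module of $H_2$. At every level $r'\ge Cd$ we have $f(A_{r'})=\langle e_2,xe_2\rangle$. The Jones–Wenzl projectors are regular at $A=-1$, so $f$ is too. By Schur orthogonality, $f(-1)$ is the Haar integral of the classical function $x$ over $\operatorname{Hom}(\pi_1H_2,SU(2))=SU(2)^g$.

We compare $f(A_r)$ with $f(-1)$ by Markov's inequality, as in the polynomial method of [CGTV]. Put $\lambda_c=-A^{2c+2}-A^{-2c-2}$. To compute $f$, encircle each of the $g$ handles by the polynomial $\prod_{c=1}^{Cd}(\beta-\lambda_c)/(\lambda_0-\lambda_c)$ in its meridian $\beta$, and evaluate in $S^3$. The diagrams have $O(d^2)$ crossings. So $f$ is a rational function of degree $O(d^2)$, and its poles in $\mathbb C^*$ are roots of unity of order $O(d)$.

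Substitute $A=-(1+iv)/(1-iv)$ and write $f=p(v)/q(v)$ in lowest terms, with $q(0)=1$. The degrees are at most $N=Cd^2$, and $q$ has no zero in $|v|<1/(Cd)$. On the interval $[0,N^{-3}]$ we therefore have $|q-1|\le\frac12$ and $|q'|\le CNd$.

The points $\tan(\pi/4r')$ are $CN^{-6}$-dense in this interval, and $|p|\le C$ at them. Markov's inequality gives $\|p'\|_\infty\le2N^5\|p\|_\infty$. Hence $\|p\|_\infty\le C+CN^{-1}\|p\|_\infty$, so $\|p\|_\infty\le C$ and
$$|f(A_r)-f(-1)|\le Cd^{10}/r.$$
This is smaller than every power of $1/d$.

It remains to estimate the Haar integrals. We have $z=t(\rho)$ for some $\rho\in SU(2)^g$. Integrating over the ball of radius $d^{-1/2}$ about $\rho$ gives $\int W^2\ge d^{-3g/2}/C$. Also $W^2\le e^{-d|t-z|^2/8}$ and $Q\le C|t-z|$. Splitting at $|t-z|=d^{-1/3}$ gives $\int QW^2\le Cd^{-1/3}\int W^2$. ∎

## 3. Recurrences

Call a sequence indexed by $r$ *negligible* if its norm is $O(e^{-D/C})$ for some $C$. Call functions $f_r:\mathbb Z^m\to\mathbb C$ *negligible on the window* if $\max_{|k|\le C\ell}|f_r(k)|$ is negligible for every $C$.

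Multiplication by $r^{O(\ell)}=e^{o(D)}$ preserves negligibility. Fixed elements of $\mathbb F$ are evaluated at $A_r$, where they have size $r^{O(1)}$.

Let $\mathbb T_m$ be the quantum torus over $\mathbb F$ generated by the invertible operators $x_i,y_i$ on functions of $k\in\mathbb Z^m$. Here $x_i$ multiplies by $A^{2k_i}$, and $y_i$ replaces $k_i$ by $k_i+1$. A finitely generated module is *holonomic* if the monomials of degree at most $n$, applied to its generators, span a space of dimension $O(n^m)$. We use these facts [Sa, GL2]:

* For a nonzero module this dimension is at least $n^m/C$. This is Bernstein's inequality, and it also holds after adjoining a variable to $\mathbb F$.
* Submodules of a holonomic module $N$ are holonomic. So are the $\mathbb T_{m-1}$-modules $N/(x_m-1)N$ and $N/(y_m-1)N$.
* The class of functions generating holonomic modules is closed under sums, products, extension by zero and affine substitutions. It contains the coloured Jones function of every framed link in $S^3$ [GL1].

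Define $S_{k-1}(y+y^{-1})=(y^k-y^{-k})/(y-y^{-1})$ for $k\in\mathbb Z$, and put
$$K_k=S_{k_1-1}(\gamma_1)\cdots S_{k_m-1}(\gamma_m),\qquad R_r(k)=\langle e_1,K_ke_2\rangle.$$

**Lemma 3.** *There is a left ideal $\mathfrak a$, with $\mathbb T_m/\mathfrak a$ holonomic, such that each $P\in\mathfrak a$ satisfies $PR_r=0$ for large $r$.*

*Proof.* Present $M$ by surgery on an $h$-component link. Let $\Phi(n,k)$ be the Kauffman bracket of this link, coloured by the $S_{n_j-1}$, together with $K_k$, multiplied by $\prod_jS_{n_j-1}(-A^2-A^{-2})$. The module $N=\mathbb T_{h+m}\Phi$ is holonomic.

At $A=A_r$, every element of $N$ is $2r$-periodic in $n$. By (T2) and the surgery formula, $R_r(k)$ is proportional to $\sum_{n\bmod 2r}\Phi(n,k)$. This summation kills $N'=\sum_j(y'_j-1)N$, where $y_j'$ shifts $n_j$. Take $\mathfrak a$ to be the annihilator of $\Phi$ in the holonomic $\mathbb T_m$-module $N/N'$. ∎

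**Lemma 4.** *Let $N=\mathbb T_m/\mathfrak a$ be holonomic. After discarding a set of levels of density zero, the following holds. Suppose that $f_r(k)$ is negligible for each fixed $k$, and that $Pf_r$ is negligible on the window for each $P\in\mathfrak a$. Then $f_r$ is negligible on the window.*

*Proof.* We induct on $m$, the case $m=0$ being trivial. Write $x=x_m$, $y=y_m$ and $B=\mathbb T_{m-1}[x^{\pm1}]$. Let $\mathbf 1$ be the generator of $N$.

*Step 1: a Bernstein–Sato relation* (cf. [Sa]). Put $N_j=\sum_{i\le j}By^i\mathbf 1$. Suppose no nonzero polynomial in $x$ kills the class of $\mathbf 1$ in $N_0/N_{-1}$. Bernstein's inequality over $\mathbb F(x)$ gives $n^{m-1}/C$ monomials of degree at most $n$ whose images there are independent over $\mathbb F[x]$.

Multiply these by $y^jx^i$ for $0\le i,j\le n$. Since $y^j$ identifies $N_0/N_{-1}$ with $N_j/N_{j-1}$, we obtain $n^{m+1}/C$ independent elements of degree at most $3n$. This contradicts holonomicity. Arguing also with $y^{-1}$, we find elements
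$$P_\pm=b_\pm(x)-\sum_{j\ge1}B_{\pm,j}\,y^{\mp j}\in\mathfrak a,\qquad 0\ne b_\pm\in\mathbb F[x],\quad B_{\pm,j}\in B.$$

*Step 2: small denominators.* We claim that for some $j_0$, outside a set of levels of density zero,
$$|b_\pm(A_r^{2j})|\ge r^{-C}\qquad\text{whenever }j_0<|j|=O(\ell).\tag{4}$$
Put $\theta=\pi/2r$, so that $A_r^{2j}=\varepsilon e^{2ij\theta}$ with $\varepsilon=\pm1$. The roots of $b_\pm$ are convergent Puiseux series $\xi(\theta)$. Since $j\theta\to0$, the factor $\varepsilon e^{2ij\theta}-\xi(\theta)$ stays away from zero unless $\xi(0)=\varepsilon$. In that case $\xi=\varepsilon e^{2i\theta\kappa(\theta)}$ for a Puiseux series $\kappa$ with $\theta\kappa\to0$. The factor then has modulus at least $\theta\,|j-\operatorname{Re}\kappa|$.

If $\operatorname{Re}\kappa$ is bounded, it suffices to take $j_0$ large. Otherwise $|\operatorname{Re}\kappa|\asymp r^a$ with $0<a<1$, and its derivative in $r$ has size $\asymp r^{a-1}$. Discard the levels at which $\operatorname{Re}\kappa$ is within $1/r$ of an integer. Since $1/r\ll r^{a-1}\ll1$, the gaps between these levels tend to infinity. This proves (4).

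*Step 3: propagation.* Fix $j$, and let $\mathfrak a_j\subset\mathbb T_{m-1}$ be the annihilator of $y^j\mathbf 1$ in $N/(x-1)N$. If $P\in\mathfrak a_j$, then some $\widetilde P=Py^j-(x-1)P'$ lies in $\mathfrak a$, and
$$\big(Pf_r(\cdot,j)\big)(k')=(\widetilde Pf_r)(k',0).$$
By induction, the finitely many slices $f_r(\cdot,j)$ with $|j|\le j_0$ are negligible on the window. We take $j_0$ larger than the degrees of $P_\pm$.

For $|j|>j_0$, use $P_\pm$ and (4). They express $f_r(k',j)$ through $(P_\pm f_r)(k',j)$ and boundedly many values $f_r(k'',j'')$ with $|j''|<|j|$ and $|k''-k'|\le C$. The coefficients are at most $r^C$. Iterating $O(\ell)$ times costs a factor $r^{O(\ell)}$, which proves the lemma. ∎

## 4. Splitting the WRT functional

Let $\mathcal B$ be the algebra of sequences of operators on $V$ that have norm $r^{O(1)}$ and change the eigenvalue of each $\tau_i$ by $o(1)$. By (T1), it contains every fixed element of $\mathcal S(\Sigma)$. It also contains polynomials in the $\gamma_i$ of degree $O(D)$ and norm $r^{O(1)}$.

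For a box $J$, let $\mathcal B(J)$ consist of those $B\in\mathcal B$ for which $1_K(\tau_i)B$ is negligible whenever $K$ is closed and disjoint from $J_i$. This is a two-sided ideal, since elements of $\mathcal B$ move spectra by $o(1)$. We have $\mathcal B(J)\cap\mathcal B(J')=\mathcal B(J\cap J')$, with the intersection taken coordinatewise. If $J$ is empty, every element of $\mathcal B(J)$ is negligible.

Define a further two-sided ideal
$$\mathcal I=\{B\in\mathcal B:\ \langle e_1,B'BB''e_2\rangle\text{ is negligible for all }B',B''\in\mathcal B\}.$$

**Lemma 5.** *If $J\cap Z=\emptyset$, then $\mathcal B(J)\subset\mathcal I$.*

*Proof.* It suffices to show that $\langle e_1,Be_2\rangle$ is negligible for $B\in\mathcal B(J)$. Put $q_1=\prod_e\big((2-u(\alpha_e))/4\big)^D$, and define $q_2$ similarly using the $\beta_e$. Then $q_ie_i=(1-O(D/r^2))e_i$, so it suffices to show that $q_1Bq_2$ is negligible.

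This operator lies in $\mathcal B(J')$, where $J'$ is the part of $J$ on which all $\alpha$- and $\beta$-coordinates are $-2$. The box $J'$ misses $Z_\Sigma$. If $q_1Bq_2$ were not negligible, then along a subsequence it would map some unit vectors to vectors of norm at least $e^{-o(D)}$. After normalization, these images would contradict Lemma 1. ∎

Choose a finite continuous partition of unity $\{\chi_b\}$ on $[-2,2]$, with $\operatorname{supp}\chi_b$ in the relative interior of a short closed interval $J_b$. For $\mathbf b=(b_1,\dots,b_m)$ put $J_{\mathbf b}=\prod J_{b_i}$. Take the intervals so short that boxes meeting different components of $Z$ are disjoint. Write $\mathbf b\sim j$ if $J_{\mathbf b}$ meets $Z_j$.

Let $p_b$ be the $D$-th Bernstein polynomial of $\chi_b$. Then $\sum p_b=1$, and $0\le p_b\le1$ on $[-2,2]$. By Hoeffding's inequality, $p_b$ is uniformly negligible on $[-2,2]$ outside any neighbourhood of $\operatorname{supp}\chi_b$. Put
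$$\Pi_{\mathbf b}=p_{b_1}(\tau_1)\cdots p_{b_m}(\tau_m)\in\mathcal B(J_{\mathbf b}),\qquad E_j=\sum_{\mathbf b\sim j}\Pi_{\mathbf b}.$$

**Lemma 6.** *If $B=\sum_{\mathbf b}B_{\mathbf b}$ with $B_{\mathbf b}\in\mathcal B(J_{\mathbf b})$, then*
$$BE_j\equiv\sum_{\mathbf b\sim j}B_{\mathbf b}\equiv E_jB\pmod{\mathcal I}.$$
*In particular, $E_j$ is central modulo $\mathcal I$.*

*Proof.* Call the middle sum $B^{(j)}$. Lemma 5 gives $B\equiv\sum_iB^{(i)}$ and $1\equiv\sum_iE_i$. For $i\ne j$, both $B^{(i)}E_j$ and $E_jB^{(i)}$ are negligible. The congruences follow. Every $B\in\mathcal B$ has a decomposition of the required kind, namely $B_{\mathbf b}=B\Pi_{\mathbf b}$. ∎

Define $\varphi_j(x)=\langle e_1,xE_je_2\rangle$. By (1), (T2) and centrality,
$$\varphi_j(x)\text{ is negligible for every fixed }x\in\ker\big(\mathcal S(\Sigma)\to\mathcal S(M)\big).\tag{5}$$

**Lemma 7.** *Put $R^j_r(k)=\varphi_j(K_k)$. For $P$ in the ideal $\mathfrak a$ of Lemma 3, $PR_r^j$ is negligible on the window.*

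*Proof.* Consider the shift operator $\psi(y)=\sum_{\mathbf b\sim j}\prod_ip_{b_i}(u(y_i+y_i^{-1}))$. We claim that, for fixed $a\in\mathbb Z^m$,
$$\psi(A^{2a}y)R_r-R_r^j\quad\text{is negligible on the window.}\tag{6}$$
It suffices to check this along an arbitrary sequence $k=k(r)=O(\ell)$. Define polynomials $q_{i,b}$ by
$$h_{i,b}(y)=y^{k_i}\,p_b\big(u(A^{2a_i}y+A^{-2a_i}y^{-1})\big),\qquad q_{i,b}(y+y^{-1})=\frac{h_{i,b}(y)-h_{i,b}(y^{-1})}{y-y^{-1}}.$$
They have degree $O(D)$, and $\sum_bq_{i,b}=S_{k_i-1}$.

On the spectrum of $\gamma_i$ we have $|y|=1$ and $|y-y^{-1}|\ge4/r$. There the argument of $p_b$ differs from $u(y+y^{-1})$ by $O(1/r)$; for $SO(3)$ this uses that $u$ is even. Hence $B_{\mathbf b}=\prod_iq_{i,b_i}(\gamma_i)$ lies in $\mathcal B(J_{\mathbf b})$, and $\sum B_{\mathbf b}=K_k$. By the definition of $R_r$,
$$\big(\psi(A^{2a}y)R_r\big)(k)=\sum_{\mathbf b\sim j}\langle e_1,B_{\mathbf b}e_2\rangle.$$
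So (6) follows from Lemma 6.

Now write $P=\sum c_{a,n}x^ay^n$. Then
$$0=\psi(y)PR_r=\sum c_{a,n}\,x^ay^n\,\psi(A^{2a}y)R_r,$$
and (6) finishes the proof. ∎

## 5. Proof of Theorem A

Suppose that $\mathcal S(M)$ is spanned by the images of fewer than $s$ elements of $\mathcal S(\Sigma)$. For each $r$ choose $a_1,\dots,a_s\in\mathbb C$, with $\max|a_j|=1$, such that $\sum a_j\varphi_j$ vanishes on those elements. Put $v=\sum a_jE_je_2$.

By (5), $\langle e_1,xv\rangle$ is negligible for every fixed $x\in\mathcal S(\Sigma)$. By Lemmas 4 and 7, along an infinite set of levels,
$$k\mapsto\langle e_1,K_kv\rangle\quad\text{is negligible on the window.}\tag{7}$$

*From ordered products to words.* Let $\mu(n)$ be the maximum of $|\langle e_1,xv\rangle|$ over words $x$ in the generators of total weight at most $n$. Let $\mu_0$ be the same maximum over words of weight at most $\ell$ whose letters are ordered as in $K_k$. The expansion of $z^n$ in the $S_k(z)$ has nonnegative coefficients with sum at most $2^n$. So $\mu_0$ is negligible by (7).

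By (2), two generators commute up to a power of $A$ and a fixed combination of words of lower weight. Sorting a word therefore gives
$$\mu(n)\le\mu_0+Cn^2\mu(n-1)\qquad(n\le\ell).$$
Thus $\mu(\ell)\le r^{O(\ell)}\mu_0$ is negligible.

*From words to spin networks.* Put $\widehat\Gamma_c=\Gamma_c/\|\Gamma_c\|$, and let $\omega_{c'}$ be a generator. By (2) and (T3), $\omega_{c'}\widehat\Gamma_c$ is a multiple of $\widehat\Gamma_{c+c'}$ plus vectors $\widehat\Gamma_{c''}$ of lower weight. The leading coefficient has modulus at least $r^{-C}$. There are at most $r^C$ other coefficients, each of modulus at most $2$.

By induction, $\widehat\Gamma_c$ is a combination of words of weight at most $|c|$ applied to $e_1$, whose coefficients have absolute sum at most $r^{C|c|}$. The generators are self-adjoint, so the bound on $\mu(\ell)$ shows that
$$\text{the projection of }v\text{ to }V_\ell\text{ is negligible.}\tag{8}$$

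*The contradiction.* Pass to a subsequence on which $|a_j|=1$ for one fixed $j$. Choose $z\in Z_j$, and take $W$ and $w$ from Lemma 2.

If $z\notin J_{\mathbf b}$, then $\|W\Pi_{\mathbf b}\|=O(e^{-d/C})$. Indeed, choose $i$ with $z_i\notin J_{b_i}$. The $i$-th factor of $W$ is $O(e^{-d/C})$ near $J_{b_i}$, the product to its right lies in $\mathcal B(J_{\mathbf b})$, and all factors have norm at most $1$. Every box containing $z$ has $\mathbf b\sim j$, and $\sum\Pi_{\mathbf b}=1$. Hence
$$Wv=a_jw+O(e^{-d/C}).$$

Since $W$ has degree $O(d)=o(\ell)$, we have $W^*V_{\ell/2}\subset V_\ell$. So by (8), the projection of $Wv$ to $V_{\ell/2}$ is negligible. As $\|w\|^2\ge d^{-C}$, the projection of $w$ to $V_{\ell/2}$ is $o(\|w\|)$. Now (3) and Lemma 2 give
$$\frac{1}{C(\log r)^{6}}\ \le\ \frac{\langle w,Qw\rangle}{\|w\|^2}\ \le\ \frac{C}{(\log r)^{10}}.$$
This is false for large $r$. ∎

## 6. Proof of Theorem B

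For hyperbolic manifolds we need the transverse case of the deformation quantization picture of [GJS, GS]. We give a direct proof.

**Lemma 8.** *If a closed manifold $M$ has $s$ distinct irreducible $SL_2(\mathbb C)$-characters with $H^1(M;\operatorname{Ad}\rho)=0$, then $\dim\mathcal S(M)\ge s$.*

*Proof.* Work over $\Lambda_n=\mathbb C[h]/(h^n)$, with $A=-1+h$. Let $\mathcal A$, $N_1$, $N_2$ be the skein modules of $\Sigma\times[0,1]$, $H_1$, $H_2$. They are free over $\Lambda_n$. By (1), the skein module of $M$ is $N_1\otimes_{\mathcal A}N_2$.

Invert the elements of $\mathcal A$ whose reductions modulo $h$ vanish at none of the given characters. This is an Ore localization, because commutators are divisible by $h$ and so $(\operatorname{ad}a)^n=0$ for all $a$. The localizations $\mathcal A',N_1',N_2'$ are flat over $\Lambda_n$. Put $T_n=N_1'\otimes_{\mathcal A'}N_2'$.

Tensor a free resolution of $N_2'$ with $N_1'$. This gives a complex of flat $\Lambda_n$-modules with $H_0=T_n$. Modulo $h$, it computes Tor of the character rings of $H_1$ and $H_2$ over that of $\Sigma$, localized at the given points.

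At these points the three character schemes are smooth, of dimensions $3g-3$, $3g-3$ and $6g-6$. The first two meet transversally, since $H^1(M;\operatorname{Ad}\rho)=0$. So the reduced complex has homology $\mathbb C^s$, concentrated in degree zero. The group $\operatorname{Tor}_1^{\Lambda_n}(T_n,\mathbb C)$ is a quotient of its $H_1$ and thus vanishes. Hence $T_n$ is free of rank $s$.

In the limit over $n$ we obtain a map $\mathcal S_{\mathbb Z}(M)\to\mathbb C[[h]]^s$. Modulo $h$ it is evaluation at the $s$ characters, so its image contains a basis. The elements mapping to this basis are independent over $\mathbb F$. ∎

*Proof of Theorem B.* The dimension is multiplicative under connected sum [Pr], and it equals one for $S^3$ and $S^1\times S^2$ [HP]. It remains to show that $\dim\mathcal S(M)\ge2$ for irreducible $M\ne S^3$.

If $b_1(M)>0$, the nonvanishing theorem of Kronheimer and Mrowka [KM, Theorem 7.21] gives an $SO(3)$-representation with $w_2\ne0$. It does not lie in the component of the trivial representation, so Theorem A applies.

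If $b_1(M)=0$, the trivial representation is isolated, so any nontrivial $SO(3)$-representation suffices. One exists if $H_1(M;\mathbb Z)\neq0$. One also exists if $M$ is a Seifert fibred homology sphere [FS] or a toroidal homology sphere [LPZ].

By geometrization, the remaining manifolds are hyperbolic. A lift of the holonomy and its complex conjugate have distinct irreducible characters, and both satisfy $H^1(M;\operatorname{Ad}\rho)=0$ by Weil rigidity. Lemma 8 applies. ∎

## 7. Proof of Theorem C

Let $X$ be the right-handed trefoil exterior, with meridian $\mu$, longitude $\lambda$ and Seifert fibre $f=\lambda+6\mu$. Then $Y=X_1\cup_TX_2$, where
$$f_1=\mu_2,\qquad f_2=\mu_1,\qquad\lambda_1=\mu_2-6\mu_1,\qquad\lambda_2=\mu_1-6\mu_2.$$
Thus $H_1(Y)=\mathbb Z/35$, generated by either meridian. This manifold is one of Motegi's examples [Mo].

### The Floer group

Every representation $\pi_1Y\to SL_2(\mathbb C)$ is abelian [Mo]. Indeed, suppose its restriction to $X_1$ is nonabelian. Then the central element $f_1=\mu_2$ maps to $\pm1$, so $\pi_1X_2$ has central image. Hence $\mu_1=f_2$ maps to $\pm1$, so $\pi_1X_1$ has central image, a contradiction. By symmetry both restrictions are abelian, and the image is generated by the commuting images of $\mu_1$ and $\mu_2$.

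So $R(Y)$ consists of one point and $17$ orbits $SL_2(\mathbb C)/\mathbb C^*$. Each orbit has complex dimension $2$ and is homotopy equivalent to $S^2$.

A nontrivial character $\chi:H_1(Y)\to\mathbb C^*$ is nontrivial on $T$, and $\chi(\mu_i)$ is not a root of the Alexander polynomial $t^2-t+1$. Mayer–Vietoris gives $H^1(Y;\mathbb C_\chi)=0$. Since also $b_1(Y)=0$, we get $H^1(Y;\operatorname{Ad}\rho)=0$ for every $\rho$. The scheme $R(Y)$ is therefore smooth.

On a smooth component of dimension $n$, the sheaf $\phi$ is a rank one local system in degree $-n$ [AM]. Our components are simply connected, so
$$\dim H^0(R(Y),\phi)=1+17\dim H^2(S^2;\mathbb C)=18.$$

### Gluing along the torus

The next lemma is closely related to the description of the skein category of the torus in [GJV].

**Lemma 9.** $\mathcal S(Y)\cong\mathcal S(X_1)\otimes_{\mathcal S(T)}\mathcal S(X_2)$.

*Proof.* Cutting links along $T$ expresses $\mathcal S(Y)$ as the tensor product of the relative skein modules of $X_1$ and $X_2$ over the skein category of $T$ [GJS]. Since $T$ separates, only objects with an even number $n$ of points occur. It suffices to show that each is a retract of a sum of empty objects. By induction, it suffices to show for $n\ge2$ that the identity lies in the ideal $I$ spanned by endomorphisms factoring through $n-2$ points.

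Place the points at $(0,j/n)\in\mathbb R^2/\mathbb Z^2$, and frame braids by a constant vector field. Let $\xi_j$ carry the $j$-th point once around its horizontal circle. Let $s_j$ be the half twist of the points $j$ and $j+1$. With a suitable common handedness, the annular braid relation gives
$$\xi_{j+1}=s_j\xi_js_j\qquad(j\in\mathbb Z/n).$$
Modulo $I$, the skein relation makes all the $s_j$ equal to the same scalar $A^{\pm1}$. Going once around gives $\xi_1\equiv A^{\pm2n}\xi_1$. Both $\xi_1$ and $1-A^{\pm2n}$ are invertible, so $1\in I$. ∎

Let $\mathbb T$ have basis $e_v$ for $v\in H_1(T)$, with $e_ve_w=A^{v\cdot w}e_{v+w}$, and let $\sigma(e_v)=e_{-v}$. By [FG], $\mathcal S(T)=\mathbb T^\sigma$, with a simple curve $v$ corresponding to $e_v+e_{-v}$. The algebra $\mathbb T$ is simple and $\sigma$ is outer. Hence $\mathbb D=\mathbb T\rtimes\langle\sigma\rangle$ is simple, and it is Morita equivalent to $\mathbb T^\sigma$ via $N\mapsto N^\sigma$.

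For primitive $v$ and $\varepsilon=\pm1$, write $N(v,\varepsilon)$ for a $\mathbb D$-module $\mathbb T/\mathbb T(e_v\pm1)$ on whose generator $\sigma$ acts by $\varepsilon$. The sign in $e_v\pm1$ will not matter.

### The trefoil module

The following description is due to Berest and Samuelson [BS]. We derive it here because the two signs $\varepsilon$ decide the answer.

**Lemma 10.** *$\mathcal S(X)\cong N^\sigma$ for a $\mathbb D$-module $N$ with an exact sequence*
$$0\to N(\lambda,-1)\to N\to N(f,+1)\to0.$$

*Proof.* Frame the trefoil $K$ by $f$. Send a link $L\subset X$ to the odd function $n\mapsto\langle L\cup S_{n-1}(K)\rangle$ on $\mathbb Z$. By the description of the solid torus in [FG], this map is $\mathbb T^\sigma$-linear. Here $e_f$ acts as the shift $y$, and $e_\mu^{\pm1}$ acts as $-x$, where $x=A^{2n}$. The involution acts by $(\sigma h)(n)=-h(-n)$.

The empty link maps to the coloured Jones function $J$. In this framing, the standard trefoil recurrence [Tr] reads
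$$(y-1)J=\frac{A^2x^5-A^{-2}x}{A^2-A^{-2}}\,U,\qquad U(n)=(-1)^nA^{6n^2}.\tag{9}$$
Passing to the zero framing divides functions by $A^{6(n^2-1)}$ and turns $e_\lambda$ into the shift. Hence $e_\lambda U=-U$. Also $\sigma U=-U$, so $\mathbb F[x^{\pm1}]U\cong N(\lambda,-1)$. This is a simple $\mathbb T$-module.

The functions $J$ and $U$ are independent over $\mathbb F[x^{\pm1}]$. Otherwise (9) would give a rational function $p$ with
$$-A^6x^6p(A^2x)-p(x)=\frac{A^2x^5-A^{-2}x}{A^2-A^{-2}}.$$
The finite nonzero poles of $p$ would be invariant under multiplication by $A^2$, so $p$ would be a Laurent polynomial. The left side would then have degree span at least $6$, whereas the right side has span $4$.

Thus $N=\mathbb TJ=\mathbb F[x^{\pm1}]J\oplus\mathbb F[x^{\pm1}]U$. By (9) and $\sigma J=J$, it fits into the stated sequence. Moreover $N^\sigma=\mathbb T^\sigma J$ is free of rank $2$ over $\mathbb F[\mu]$.

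The module $\mathcal S(X)$ is also free of rank $2$ over $\mathbb F[\mu]$ [Bu2]. Its submodule $\mathbb T^\sigma\cdot\emptyset$ maps onto $N^\sigma$. So this submodule is isomorphic to $N^\sigma$ and has finite codimension. The simple infinite-dimensional algebra $\mathbb T^\sigma$ has no nonzero finite-dimensional module. Hence the submodule is all of $\mathcal S(X)$. ∎

### The count

Reversing the orientation of $T$ reverses the product of $\mathbb T$, so Lemma 10 describes $\mathcal S(X_1)$ equally well as a right module. Lemma 9 and Morita equivalence give
$$\mathcal S(Y)\cong N_1\otimes_{\mathbb D}N_2=(N_1\otimes_{\mathbb T}N_2)^\sigma.$$

Let $v,w$ be primitive, with $\Delta=|v\cdot w|$ odd. The module $N(w,\varepsilon')$ is graded by $H_1(T)/\mathbb Zw\cong\mathbb Z$, with one-dimensional pieces, and $e_v$ shifts degrees by $\pm\Delta$. So $e_v\pm1$ is injective on it, and its cokernel is a sum of lines indexed by $\mathbb Z/\Delta$.

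This cokernel is $N(v,\varepsilon)\otimes_{\mathbb T}N(w,\varepsilon')$. The involution permutes the lines by negation, and acts on the only fixed line by $\varepsilon\varepsilon'$. Therefore $\operatorname{Tor}_1$ vanishes and
$$\dim N(v,\varepsilon)\otimes_{\mathbb D}N(w,\varepsilon')=\tfrac12(\Delta+\varepsilon\varepsilon').$$

Since the $\operatorname{Tor}_1$ groups vanish, $\dim\mathcal S(Y)$ is the sum of four contributions:

| Pair of slopes | $\Delta$ | $\varepsilon\varepsilon'$ | Dimension |
|---|---|---|---|
| $\lambda_1,\lambda_2$ | 35 | $+1$ | 18 |
| $\lambda_1,f_2$ | 1 | $-1$ | 0 |
| $f_1,\lambda_2$ | 1 | $-1$ | 0 |
| $f_1,f_2$ | 1 | $+1$ | 1 |

Hence $\dim\mathcal S(Y)=19$. ∎

**Remarks.** For the connected sum of $k$ copies of $Y$, the two sides of the conjecture are $19^k$ and $18^k$, so their ratio is unbounded.

The character ring of $Y$ has dimension $18$, so the extra class is lost on completing at $A=-1$. Theorem C therefore does not conflict with the comparison theorem for analytic deformation quantization modules proved in [GS].

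Our example uses an essential torus. We do not know whether the conjectured formula holds for all non-Haken manifolds.
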